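\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

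\title{The Ramadanov conjecture for arbitrary Reinhardt domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ramadanov conjecture for all smoothly bounded strongly pseudoconvex Reinhardt domains, complete or not, in every dimension. The Bergman kernel of such a domain has no logarithmic term if and only if the boundary is spherical. This happens exactly for the complex ellipsoids and for an explicit family of domains of Burns--Shnider type. In particular, in dimension at least two the logarithmic term never vanishes for a Reinhardt domain contained in the complex torus. The conjecture follows for domains in $n$-dimensional Stein manifolds with an effective action of the $n$-torus. We also show that the ellipsoids are the only strongly pseudoconvex Reinhardt domains with algebraic Bergman kernel. The proof combines a congruence between moment polynomials with a reflection principle for the Radon transform of a convex body.
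\end{abstract}

\maketitle

\section{Introduction}

Let $D=\{\rho>0\}$ be a smoothly bounded strongly pseudoconvex domain in $\C^n$, $n\geq 2$. Fefferman \cite{Fe1} proved that its Bergman kernel on the diagonal has the form
\[
K=\frac{\phi}{\rho^{n+1}}+\psi\log\rho,\qquad \phi,\psi\in C^\infty(\ol D).
\]
The boundary is called \emph{Bergman logarithmically flat} if $\psi$ vanishes to infinite order on it. This is a local CR invariant condition. It holds if $\p D$ is \emph{spherical}, that is, locally CR equivalent to the sphere. In $\C^2$ the converse is a classical theorem of Burns, Graham \cite{Gr} and Boutet de Monvel \cite{Bo2}.

\smallskip

{\bf Theorem 1.} {\it A Bergman logarithmically flat strongly pseudoconvex hypersurface in $\C^2$ is spherical.}

\smallskip

The Ramadanov conjecture \cite{Ra}, in its present form, asserts the same for the boundary of a smoothly bounded strongly pseudoconvex domain in $\C^n$, for every $n$.

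For $n\geq 3$ the conjecture cannot be proved locally. Engli\v{s} and Zhang \cite{EZ} found non-spherical logarithmically flat circle bundles over compact Hermitian symmetric spaces, and Ebenfelt, Xiao and Xu \cite{EXX1} found a counterexample in a singular Stein space. Xiao \cite{X} showed that the hypersurfaces
\begin{equation}\label{eqxiao}
|z_n|^2=\prod_{j=1}^{n-1}(1-|z_j|^2)^{k_j},\qquad |z_1|,\dots,|z_{n-1}|<1,
\end{equation}
with positive integers $k_j$, are logarithmically flat. His Poincar\'e type rigidity theorem shows that they carry infinitely many distinct local CR structures, all of which occur on compact circle bundles. He asked whether compact logarithmically flat hypersurfaces with transverse symmetry can be classified. See \cite{EXX2} for later developments.

The positive results known to us for $n\ge3$ are perturbative. Hirachi \cite{Hi} treated real ellipsoids near the ball; see also the discussion in \cite{CE}. Lu and Shi \cite{LuS} proved local rigidity for circle bundles over compact Hermitian symmetric spaces, and \cite{LT,LPZ} contain analogous results for the Szeg\H{o} kernel. Reinhardt domains have served as a test case since the conjecture was posed. They were studied by Boichu and Coeur\'e \cite{BC}, and Nakazawa \cite{Na} settled the complete Reinhardt domains in $\C^2$.

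In this paper we settle the conjecture for all Reinhardt domains in all dimensions. Besides the ball, the following domains occur. They are modelled on an example of Burns and Shnider \cite{BS}.

\begin{definition}\label{D1}
Let $y_-<y_+$, $\lambda_j>0$ and $\gamma_j\in\R$ for $1\le j\le n-1$. The \emph{Burns--Shnider domain} with these parameters is the set of $(z,w)\in\C^*\times\C^{n-1}$ such that
\[
y_-<\log|z|^2<y_+,\qquad \sum_{j=1}^{n-1}\lambda_j|z|^{2\gamma_j}|w_j|^2<\sin\Big(\pi\,\frac{\log|z|^2-y_-}{y_+-y_-}\Big).
\]
\end{definition}

\begin{theorem}\label{T1}
Let $D\subseteq\C^n$, $n\geq2$, be a bounded Reinhardt domain with $C^\infty$ strongly pseudoconvex boundary. The following are equivalent.

(1) $\p D$ is Bergman logarithmically flat.

(2) $\p D$ is spherical.

(3) Either $D=\{\sum\lambda_j|z_j|^2<1\}$ with all $\lambda_j>0$, or $D$ is a Burns--Shnider domain after a permutation of the coordinates.
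\end{theorem}

\begin{remark}
The hypersurfaces \eqref{eqxiao} are themselves Reinhardt. So even with full torus symmetry the local version of the theorem is false, and the proof has to use the whole boundary. We assume neither completeness, nor real analyticity, nor closeness to a model. The conjecture for domains without symmetry is not settled here.
\end{remark}

The theorem applies in the following intrinsic form.

\begin{corollary}\label{C1}
Let $D$ be a relatively compact domain with smooth strongly pseudoconvex boundary in a Stein manifold of dimension $n\ge2$. Assume that the torus $T^n$ acts effectively on $D$ by biholomorphisms. If $\p D$ is Bergman logarithmically flat, then it is spherical, and $D$ is biholomorphic to the ball or to a Burns--Shnider domain.
\end{corollary}

In dimension two, algebraicity of the Bergman kernel characterizes the ball among strongly pseudoconvex domains \cite{EXX1}. That paper raises the same question in higher dimensions. We answer it for Reinhardt domains.

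\begin{corollary}\label{C2}
Let $D$ be as in Theorem \ref{T1}. Its Bergman kernel is algebraic if and only if $D=\{\sum\lambda_j|z_j|^2<1\}$ for some $\lambda_j>0$.
\end{corollary}

We now describe the main difficulties and ideas. As in \cite{BC,Na}, we start from the monomial expansion of $K$. Logarithmic flatness becomes a condition on the reciprocals of the moments of $D$, which is a form of Kashiwara's inversion principle \cite{Ka}. The condition concerns only asymptotic series, and these diverge in general. The main difficulty is to turn it into an exact statement. The way to do so depends on the number $d$ of coordinate hyperplanes that miss $D$.

If $d\le1$, the moments are governed by polynomials whose roots lie in an arithmetic progression. We prove a congruence between these sets of roots modulo large primes. It forces the Laplace transform of their limiting distribution to be periodic, and this determines $D$.

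If $d\geq2$, there are no such polynomials. This case includes all domains in $(\C^*)^n$ and is the harder one. By interpolating the moments to the exponent $-1$, we reduce it to a problem about a convex body in $\R^d$. We then continue the section function of the body by reflection. For even $d$ the continuation has a singularity which the Radon inversion formula forbids. For odd $d$ it has no real singularity. We show that it is entire, and then that it is a polynomial. A theorem of Koldobsky, Merkurjev and Yaskin \cite{KMY} leaves only the ellipsoids, which are excluded directly. The use of the parity of $d$ and of the inversion formula is inspired by the work on polynomially integrable bodies in \cite{Ag,KMY}.

The paper is organized as follows. In \S2 we check the examples, express flatness through the moments, and prove that a flat boundary is real analytic. Theorem \ref{T1} is proved in \S3, and the corollaries in \S4.

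\section{Examples and preparations}

We write $\N=\{0,1,2,\dots\}$ and $\one=(1,\dots,1)$. The standard basis vectors are $e_j$, the Heaviside function is $Y$, and $1_B$ is the indicator function of a set $B$. The word \emph{flat} means Bergman logarithmically flat, and \emph{analytic} means real analytic.

\subsection{The examples}

\begin{example}\label{e1}
Consider a Burns--Shnider domain and set $\zeta=\pi(\log z-y_-/2)/(y_+-y_-)$ for a local branch of $\log z$. The sine in Definition \ref{D1} equals $\sin(\zeta+\ol\zeta)=|e^{-i\zeta}|^2\im e^{2i\zeta}$. Hence the local biholomorphism
\[
Z=e^{2i\zeta},\qquad W_j=\sqrt{\lambda_j}\,z^{\gamma_j}e^{i\zeta}w_j
\]
takes the domain, near any boundary point, to $\{\im Z>\|W\|^2\}$. So the boundary is smooth, strongly pseudoconvex and spherical.
\end{example}

This gives (3)$\Rightarrow$(2) in Theorem \ref{T1}, and (2)$\Rightarrow$(1) was recalled above. It remains to prove (1)$\Rightarrow$(3).

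\subsection{The shadow of a Reinhardt domain}\label{ssshadow}

Let $D$ be as in Theorem \ref{T1}. Near $\p D$ we take for $\rho$ the signed distance function, which is torus invariant. By Whitney's theorem on even functions, it is a smooth function of $|z_1|^2,\dots,|z_n|^2$. In particular every coordinate subspace meets $\p D$ transversally, and so a coordinate hyperplane that misses $D$ also misses $\ol D$.

Let $d$ be the number of coordinate hyperplanes that miss $D$, and put
\[
a=\max(d,1),\qquad b=n-a,\qquad \kappa=\frac{a-1}{2}.
\]
Order the coordinates as $(z,w)\in\C^a\times\C^b$, so that each $\{w_j=0\}$ meets $D$. Set $y_i=\log|z_i|^2$ and $t_j=|w_j|^2$. Let $\Om\subseteq\R^a\times[0,\infty)^b$ be the image of $D\cap\{z_1\cdots z_a\ne0\}$, and let
\[
\Om_y=\{t:(y,t)\in\Om\},\qquad B=\{y:(y,0)\in\Om\}.
\]

We use the standard properties of pseudoconvex Reinhardt domains \cite{JP}. The set $\Om$ is preserved when any $t_j$ is decreased, and $\Om\cap\{t>0\}$ is convex in the coordinates $(y,\log t)$. Strong pseudoconvexity means that the boundary of this convex set has positive curvature. The same holds for the intersection of $D$ with a coordinate subspace. Thus $B=(-\infty,y_+)$ if $d=0$, and $B=(y_-,y_+)$ if $d=1$. If $d\geq 2$, then $B$ is a bounded convex domain whose boundary is smooth and positively curved.

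We also have
\begin{equation}\label{eqmono}
\p\rho/\p t_j<0\quad\text{on }\p D,\qquad 1\le j\le b.
\end{equation}
Indeed, where $t_j=0$ the vector $\p/\p w_j$ is complex tangential, and its Levi form is $-\p\rho/\p t_j$. Where $t_j>0$, monotonicity gives $\p\rho/\p t_j\le0$. If equality held, strict convexity would show that decreasing $t_j$ leads out of $\ol D$, which is impossible. When $d=0$, \eqref{eqmono} also holds for $t_0=|z|^2$.

Let $h(\xi)=\sup_B\xi\cdot y$ be the support function of $B$. Fix a unit vector $\theta\in\R^a$, with $\theta=1$ if $a=1$. Let $y(\theta)\in\p B$ be the point with outer normal $\theta$, and write $y=y(\theta)+x+\sigma\theta$ with $x\perp\theta$. Near $(y(\theta),0)$ we have
\begin{equation}\label{eqgraph}
\Om=\{r>0\},\qquad r=-\sigma-\varphi(x,t),\qquad c_j(x):=\frac{\p\varphi}{\p t_j}(x,0)>0.
\end{equation}
Here $\varphi(\cdot,0)$ has a nondegenerate minimum $0$ at $x=0$. The slices $\Om_y$ shrink to $\{0\}$ as $y\to y(\theta)$. When $a=1$ there is no variable $x$.

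\subsection{Moments and the boundary singularity}

For $\al\in\N^b$ put
\[
L(\xi,\al)=\int_\Om e^{\xi\cdot y}\,t^\al\,dy\,dt,
\]
where $\re\xi>0$ if $d=0$. The square integrable monomials form an orthogonal basis of the Bergman space. Hence
\[
\K:=\pi^ne^{y_1+\dots+y_a}K=\sum_{\al\in\N^b}\K_\al(y)\,t^\al,\qquad \K_\al(y)=\sum_\nu\frac{e^{\nu\cdot y}}{L(\nu,\al)},
\]
where $\nu$ runs over $\Z^a$, or over the positive integers if $d=0$.

Let $\ell_\al(k)$ be the asymptotic expansion of $e^{-kh(\theta)}L(k\theta,\al)$ as $k\to+\infty$. By \eqref{eqgraph},
\begin{equation}\label{eqell}
\ell_\al(k)=k^{-1}\iint e^{-k\varphi(x,t)}\,t^\al\,dx\,dt .
\end{equation}
Integrals of this kind always denote the formal series given by Laplace's method at the origin, with $t\ge0$. The series \eqref{eqell} has the form $k^{-\kappa}F(k)$, where $F$ is a Laurent series in $1/k$. For such series we write
\[
(k^{-\kappa}F(k))^\vee=k^{-\kappa}F(-k).
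\]

\begin{lemma}\label{lmsymbol}
Near $y(\theta)$, and modulo functions smooth on $\ol B$,
\[
\K_\al(y)=\int_1^\infty e^{k(\sigma+\varphi(x,0))}\,T_\al(k,x)\,dk,
\]
where $T_\al$ is a classical symbol with an expansion in integer powers of $k$. This expansion satisfies
\begin{equation}\label{eqinv}
\ell_\al^\vee(k)\int e^{-k\varphi(x,0)}\,T_\al(-k,x)\,dx=(-2\pi)^{a-1}.
\end{equation}
\end{lemma}

\begin{proof}
By Laplace's method, $1/L(\xi,\al)$ is $e^{-h(\xi)}$ times a classical symbol for large $|\xi|$. If $d=0$, we multiply it by a cutoff which vanishes for $\xi\le1/2$ and equals $1$ for $\xi\ge1$. Poisson summation gives
\[
\K_\al(y)=\sum_{m\in\Z^a}\int\frac{e^{\xi\cdot(y+2\pi im)}}{L(\xi,\al)}\,d\xi,\qquad y\in B.
\]
For $y\in\ol B$, the phase $\xi\cdot(y+2\pi im)-h(\xi)$ has nonpositive real part, and its gradient has length at least $2\pi|m|$. For $m\ne0$, each integration by parts gains a factor $|m|^{-1}|\xi|^{-1}$. So the terms with $m\neq0$ have a sum which is smooth on $\ol B$.

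In the term $m=0$, only directions near $\theta$ contribute to the singularity at $y(\theta)$. Move the origin to $y(\theta)$, which does not change $e^{\xi\cdot y}/L$. Write $\xi=k(\theta+\eta)$ with $\eta\perp\theta$, and
\[
1/L(\xi,\al)\sim e^{-kh(\theta+\eta)}k^{\kappa}R(k,\eta),
\]
where $R$ is a Laurent series in $1/k$. The functions $h(\theta+\eta)$ and $\varphi(x,0)$ are Legendre transforms of each other. Therefore
\begin{equation}\label{eqS}
\int e^{k(\eta\cdot x-h(\theta+\eta))}R(k,\eta)\,d\eta\sim e^{k\varphi(x,0)}k^{-\kappa}S(k,x)
\end{equation}
for a Laurent series $S$. This proves the first assertion, with $T_\al\sim k^{a-1}S$.

Laplace's method and the method of stationary phase have the same coefficients. So \eqref{eqS} holds term by term for $k=i\tau$, $\tau\to+\infty$, with a cutoff near $\eta=0$. By Fourier inversion, the integral of its left side over $x$ is then $(2\pi/\tau)^{a-1}R(i\tau,0)$. Write $\int e^{-k\varphi(x,0)}S(-k,x)\,dx=k^{-\kappa}Z(k)$. The integral of the right side is $(i\tau)^{-\kappa}(-i\tau)^{-\kappa}Z(-i\tau)$. Hence $Z(k)=(2\pi)^{a-1}R(-k,0)$. Since $\ell_\al^\vee=k^{-\kappa}/R(-k,0)$, this is \eqref{eqinv}.
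\end{proof}

For $j\ge0$, the integral $\int_1^\infty e^{-ks}k^j\,dk$ equals $j!\,s^{-j-1}$ up to a smooth function. For $j<0$ it equals a nonzero multiple of $s^{-j-1}\log s$ up to a smooth function. So the singularity of $\K_\al$ determines the expansion of $T_\al$.

Suppose now that $\p D$ is flat. Near $(y(\theta),0)$, and modulo smooth functions,
\begin{equation}\label{eqpolar}
\K=\sum_{j=0}^n\frac{j!\,P_j(x,t)}{r^{j+1}}=\int_0^\infty e^{k(\sigma+\varphi(x,t))}P(k,x,t)\,dk,\qquad P=\sum_{j=0}^nP_jk^j.
\end{equation}
Comparing the coefficients of $t^\al$ gives an identity of formal power series in $t$:
\begin{equation}\label{eqgen}
e^{k(\varphi(x,t)-\varphi(x,0))}P(k,x,t)=\sum_\al T_\al(k,x)\,t^\al .
\end{equation}
In particular, the expansion of each $T_\al$ is a polynomial in $k$. From now on $T_\al$ denotes this polynomial.

\subsection{Analyticity of a flat boundary}

We use the following standard property of Fefferman's expansion; see \cite{Fe2}, or the explicit algorithm in \cite{Bo1,HKN}. Suppose a domain is given near $0\in\C\times\C^{n-1}$ by $\re\zeta+\|v\|^2+N(v,\ol v)<0$, with $N=O(\|v\|^3)$. Then at $(\zeta,v)=(-s,0)$,
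\[
K=\sum_{j=0}^nK_js^{j-n-1}+K_{n+1}\log s+O(1),
\]
where each $K_j$ is a universal polynomial in the Taylor coefficients of $N$ at $0$.

\begin{proposition}\label{prpnan}
If $\p D$ is flat, then $\p D$ is analytic. Moreover, near each boundary point $K$ is the sum of a smooth function and of $\rho^{-n-1}$ times an analytic function.
\end{proposition}

\begin{proof}
Give weight $m-2$ to the Taylor coefficients of $N$ of order $m$. The dilations $(\zeta,v)\mapsto(\lambda^2\zeta,\lambda v)$ show that $K_j$ has weight $2j$. By unitary invariance,
\[
K_{n+1}=c\,\Delta^{n+2}N(0)+\big(\text{a polynomial in coefficients of order}<2n+4\big).
\]
To see that $c\ne0$, consider $\{|z|^2+\|w\|^2+\epsilon\|w\|^{2n+4}<1\}$ with $\epsilon>0$, near $(1,0)$. Its jet of order $2n+3$ is that of the ball. By \eqref{eqell}, its series $\ell_0$ is that of the ball times $1-c'\epsilon k^{-n-1}+O(k^{-n-2})$, with $c'>0$. By \eqref{eqinv} we have $T_0\sim1/\ell_0$, which for the ball is a polynomial of degree $n$. So $T_0$ has a nonzero term in $k^{-1}$. Thus $K_{n+1}\ne0$, and $c\ne0$.

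At any point of $\p D$, some coordinate satisfies $z_j\,\p\rho/\p z_j\neq0$. Put $\zeta=\pm2\log z_j$ and let $v$ be the other coordinates. Then $D$ is locally $\{\re\zeta+\varphi(v,\ol v)<0\}$, with $\varphi$ strictly plurisubharmonic. At each nearby point this is brought to the form above by a linear change of $v$ and by adding a holomorphic quadratic polynomial in $v$ to $\zeta$. These changes can be chosen to depend analytically on the $2$-jet of $\varphi$. So $K_{n+1}=0$ is an analytic quasilinear equation for $\varphi$ of order $2n+4$. Its principal symbol is a nonzero multiple of $(\varphi^{i\ol j}\xi_i\ol{\xi_j})^{n+2}$. Smooth solutions of analytic elliptic equations are analytic \cite{Mo}, so $\varphi$ is analytic. Then so are the coefficients $K_0,\dots,K_n$.
\end{proof}

By torus invariance, $\rho$ and the functions $\varphi$ and $P_j$ in \eqref{eqgraph} and \eqref{eqpolar} are then analytic in $(y,t)$, up to and including $t_j=0$.

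\section{Proof of Theorem \ref{T1}}

Throughout this section $\p D$ is flat. In \S\ref{ssone} we identify $D$ when $d\le1$. In \S\S\ref{ssred}--\ref{ssodd} we show that $d\geq2$ is impossible.

\subsection{Domains that miss at most one hyperplane}\label{ssone}

Here $a=1$ and $b=n-1\ge1$. If $d=1$, let $c'_j$ be the analogues of the numbers $c_j$ at the endpoint $y_-$, and put
\[
\om=y_+-y_-,\qquad\gamma_j=\om^{-1}\log(c_j/c_j').
\]
Write $N=|\al|+n$. By \eqref{eqinv} we have $T_\al\ell_\al=1$. So $T_\al$ has degree $N$ and leading coefficient $c^{\al+\one}/\al!$.

\begin{lemma}\label{lmroots}
We have
\begin{equation}\label{eqexact}
T_\al(\xi)L(\xi,\al)=
\begin{cases}
e^{\xi y_+}, & d=0,\\
e^{\xi y_+}+(-1)^N(c/c')^{\al+\one}e^{\xi y_-}, & d=1.
\end{cases}
\end{equation}
There is a set $Z_\al$ of $N$ distinct integers, nonnegative if $d=0$, such that the roots of $T_\al$ are
\[
-m\quad(d=0),\qquad \gamma\cdot(\al+\one)+\frac{\pi i}{\om}(2m-N+1)\quad(d=1),\qquad m\in Z_\al .
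\]
\end{lemma}

\begin{proof}
Let $M(y)=\int_{\Om_y}t^\al dt$. Write $t=s\vartheta$ with $\vartheta$ in the standard simplex. By \eqref{eqmono}, $\Om_y=\{s<R(y,\vartheta)\}$, where $R$ is analytic and has simple zeros at the finite endpoints of $B$. Hence $M$ is analytic on $B$ and at these endpoints, and
\[
M(y)\sim\frac{\al!}{c^{\al+\one}}\,\frac{(y_+-y)^{N-1}}{(N-1)!}\quad\text{as }y\to y_+ .
\]
The same holds at $y_-$ with $c'$ if $d=1$. If $d=0$, then $M$ is an analytic function of $e^y$ at $0$.

Integration by parts gives $\ell_\al=\sum_j(-1)^jM^{(j)}(y_+)k^{-j-1}$. Since $T_\al\ell_\al$ contains no negative powers of $k$, the Taylor series of $T_\al(-\p_y)M$ at $y_+$ vanishes. So $T_\al(-\p_y)M=0$ on $B$. As $M$ vanishes to order $N-1$ at the endpoints,
\[
T_\al(-\p_y)(M1_B)=\delta_{y_+}+(-1)^N(c/c')^{\al+\one}\delta_{y_-},
\]
where the last term is absent if $d=0$. The Laplace transform of this identity is \eqref{eqexact}.

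If $d=0$, then $L(\cdot,\al)$ continues meromorphically to $\C$, with at most simple poles at $0,-1,-2,\dots$. If $d=1$, then $L(\cdot,\al)$ is entire and the right side of \eqref{eqexact} has simple zeros. In both cases the description of the roots follows.
\end{proof}

In both cases the roots have the form $\Lambda_0+\Lambda\cdot\al+\tau m$, where
\[
\Lambda=0,\ \ \tau=-1\quad(d=0);\qquad\Lambda=\gamma-\frac{\pi i}{\om}\one,\ \ \tau=\frac{2\pi i}{\om}\quad(d=1).
\]

\begin{lemma}\label{lmpower}
For $q\in\N$, the sum $S_q(\al)=\sum_{m\in Z_\al}m^q$ is a polynomial in $\al$ of degree at most $q+1$.
\end{lemma}

\begin{proof}
It suffices to prove this for the power sums of the roots $\xi_i$ of $T_\al$. The case $q=0$ is clear. Let $X_1,\dots,X_b$ be independent random variables with densities $x^{\al_j}e^{-x}/\al_j!$ on $(0,\infty)$. Substituting $t_j=X_j/(kc_j)$ in \eqref{eqell} gives the formal identity
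\[
\prod_i(1-\xi_i/k)^{-1}=\mathbb E\,\exp\Big(\sum_{|\nu|\ge2}\varphi_\nu k^{1-|\nu|}X^\nu\Big),
\]
with constants $\varphi_\nu$ independent of $\al$. Take logarithms. Then $\sum_i\xi_i^q$ is a fixed linear combination of joint cumulants of monomials $X^{\nu_1},\dots,X^{\nu_s}$ with $\sum(|\nu_i|-1)=q$.

We apply the formula of Leonov and Shiryaev \cite{LS}. Such a cumulant is a sum over those partitions of the $q+s$ linear factors which connect the $s$ monomials. Each partition contributes the product of the cumulants of its blocks. A connecting partition has at most $q+1$ blocks. The cumulant of a block with $m$ elements is $0$ or $(m-1)!(\al_j+1)$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lmcong}
Fix $C>0$. For all large primes $p$, all $\al$ with $|\al|\le Cp$, and all $j$,
\[
\sum_{m\in Z_{\al+pe_j}}e^{2\pi im/p}=\sum_{m\in Z_\al}e^{2\pi im/p}.
\]
\end{lemma}

\begin{proof}
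Let $0\le q\le p-2$. By Lemma \ref{lmpower}, the $p$-th difference of $S_q$ in the direction $e_j$ vanishes. The values of $S_q$ are integers, and $p$ divides $\binom pi$ for $0<i<p$. Hence $S_q(\al+pe_j)\equiv S_q(\al)$ modulo $p$.

For $x\in\Z/p$, let $\chi(x)$ be the number of elements of $Z_{\al+pe_j}$ in the class $x$, minus the corresponding number for $Z_\al$. We have shown that $\sum_x\chi(x)x^q\equiv0$ for $0\le q\le p-2$. These $p-1$ equations are independent, and the constants solve them. So $\chi$ is constant modulo $p$. On the other hand $S_2=O(p^3)$, so all elements of the two sets are $O(p^{3/2})$. They are distinct, and therefore $\chi=O(p^{1/2})$. For large $p$ it follows that $\chi$ is constant, which gives the lemma.
\end{proof}

We now let $\al$ tend to infinity. For $\be\in(0,\infty)^b$ and a large integer $M$, let $\al$ be the componentwise integer part of $M\be$, and put
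\[
\mu_{\be,M}=\frac1M\sum_{m\in Z_\al}\delta_{m/M}.
\]
By Lemma \ref{lmpower}, the $q$-th moment of $\mu_{\be,M}$ tends to $s_q(\be)$, where $s_q$ is the part of $S_q$ of degree $q+1$. Let $\mu_\be$ be a weak limit point as $M\to\infty$. It has moments $s_q(\be)$, mass $|\be|=\sum\be_j$, and a density between $0$ and $1$.

Let $H(\xi,\be)=\sup_\Om(\xi y+\be\cdot\log t)$. This is the support function of the logarithmic image of $D$, and it is the limit of $M^{-1}\log L(M\xi,\al)$. Put $\xi_0=\re\Lambda\cdot\be$. Take a real $\xi\neq\xi_0$, with $\xi>0$ if $d=0$. From \eqref{eqexact} and Stirling's formula we get
\begin{equation}\label{eqH}
H(\xi,\be)=G(\xi)-\int\log|\xi-\Lambda\cdot\be-\tau x|\,d\mu_\be(x)+\sum_j\be_j\Big(\log\frac{\be_j}{c_j}-1\Big).
\end{equation}
Here $G(\xi)=\xi y_+$ for $\xi>\xi_0$, and $G(\xi)=\xi y_-+\om\xi_0$ for $\xi<\xi_0$.

\begin{proposition}\label{prpnmu}
The measure $\mu_\be$ is Lebesgue measure on $[0,|\be|]$.
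\end{proposition}

\begin{proof}
The derivative $\p_\xi H$ is the $y$-coordinate of the point where the supremum is attained. For large $\xi$, this point solves $t_j\,\p\varphi/\p t_j=\be_j/\xi$. By the inverse function theorem, $\p_\xi H=y_+-F(\be/\xi)$, where $F$ is holomorphic near $0\in\C^b$ and $F(0)=0$. The roots of $T_\al$ are symmetric under conjugation, so \eqref{eqH} gives
\[
F(\be/\xi)=\int\frac{d\mu_\be(x)}{\xi-\Lambda\cdot\be-\tau x}.
\]
Expand both sides as $\xi\to+\infty$. We see that $\int(\Lambda\cdot\be+\tau x)^qd\mu_\be$ is the part of degree $q+1$ of the Taylor series of $F$. Hence $|s_q(\be)|\le(C\|\be\|)^{q+1}$ for all $\be\in\C^b$. In particular $\mu_\be$ has compact support, it is determined by its moments, and $\mu_{\be,M}\to\mu_\be$.

The function $\Phi=\sum_qs_q/q!$ is entire of exponential type on $\C^b$, and
\[
\Phi(\zeta\be)=\zeta\int e^{\zeta x}d\mu_\be(x),\qquad\zeta\in\C,\quad\be\in(0,\infty)^b.
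\]
Divide the identity of Lemma \ref{lmcong} by $p$ and let $M=p\to\infty$. This gives $\Phi(2\pi i(\be+e_j))=\Phi(2\pi i\be)$. So $\Phi$ has period $2\pi i$ in each variable. Being of exponential type, it is a finite sum
\[
\Phi(\be)=\sum_{v\in\mathcal V}\epsilon_ve^{v\cdot\be},\qquad\mathcal V\subseteq\Z^b,\quad\epsilon_v\neq0.
\]
Thus the density of $\mu_\be$ is a step function with derivative $-\sum\epsilon_v\delta_{v\cdot\be}$. For $\xi>\xi_0$ we obtain
\begin{equation}\label{eqHxx}
\p_\xi^2H=\frac1\tau\sum_{v\in\mathcal V}\frac{\epsilon_v}{\xi-(\Lambda+\tau v)\cdot\be}.
\end{equation}
The polar hyperplanes in $(\xi,\be)$ on the right are distinct, so they cannot cancel.

{\bf Case I:} $d=1$. The supremum defining $H$ is attained at a point with $t>0$, where the boundary is analytic and positively curved. So $H$ is analytic on $\R\times(0,\infty)^b$. Hence no polar hyperplane of \eqref{eqHxx} contains a point $(\xi_0,\be)$. This means that $(2v-\one)\cdot\be\ne0$ for all $\be\in(0,\infty)^b$. Therefore each $v\in\mathcal V$ has all $v_j\le0$ or all $v_j\ge1$. It follows that the density is a constant $\epsilon$ on $(0,|\be|)$. By \eqref{eqH}, the one-sided limits of $\p_\xi H$ at $\xi_0$ are $y_+-\epsilon\om/2$ and $y_-+\epsilon\om/2$. They agree, so $\epsilon=1$.

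{\bf Case II:} $d=0$. Every $\mu_\be$ is supported in $[0,\infty)$, so $\mathcal V\subseteq\N^b$. Near the point where $\p D$ meets the $w_j$-axis, write the boundary as $\log t_j+\wt\varphi=0$. Here $\wt\varphi$ is analytic in $t_0=e^y$ and the other $t_i$, and its first derivatives are positive. For $(\xi,\be)$ near $(0,e_j)$, the maximum point solves
\[
t_0\,\p\wt\varphi/\p t_0=\xi/\be_j,\qquad t_i\,\p\wt\varphi/\p t_i=\be_i/\be_j\quad(i\ne 0,j).
\]
So $t_0/\xi$ is analytic and nonzero near $(0,e_j)$. Since $\p_\xi H=\log t_0$, the function $\p_\xi^2H-1/\xi$ is analytic there. By \eqref{eqHxx}, $\epsilon_0=-1$, and $v_j\ne0$ for every nonzero $v\in\mathcal V$. This holds for each $j$, so the density equals $1$ on $(0,|\be|)$.

In both cases the interval $(0,|\be|)$ carries the whole mass $|\be|$.
\end{proof}

By \eqref{eqH} and Proposition \ref{prpnmu}, the support function $H$, and hence $D$, is determined by $(y_+,c)$ if $d=0$ and by $(y_\pm,c,c')$ if $d=1$. These data are realized by the ellipsoid $\{e^{-y_+}|z|^2+\sum c_j|w_j|^2<1\}$ in the first case. In the second they are realized by the Burns--Shnider domain with parameters $y_\pm$, $\gamma_j$ and $\lambda_j=\pi\om^{-1}c_je^{-\gamma_jy_+}$. These models are flat, so the same argument applies to them. Therefore $D$ equals the corresponding model. This proves Theorem \ref{T1} when $d\le1$.

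\subsection{Reduction to a convex body}\label{ssred}

From now on $a=d\geq2$. We call a distribution $u$ on $\R^a$ \emph{admissible} if it has the following three properties:
\begin{itemize}
\item it is supported in $\ol B$;
\item it is analytic in $B$;
\item near each point of $\p B$ it is a finite sum $\sum\p^\nu(g_\nu1_B)$ with analytic $g_\nu$.
\end{itemize}
For such $u$ and a unit vector $\theta$, let $\ell(\theta,k)$ and $\wt\ell(\theta,k)$ be the asymptotic expansions, as $k\to+\infty$, of
\[
e^{-kh(\theta)}\int_Be^{k\theta\cdot y}dy\qquad\text{and}\qquad e^{-kh(\theta)}\langle u,e^{k\theta\cdot y}\rangle .
\]

\begin{proposition}\label{prpnred}
There is an admissible $u$ such that
\begin{equation}\label{eqkey}
\wt\ell(\theta,k)\,\ell^\vee(\theta,k)=1\quad\text{for every }\theta\in S^{a-1}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prpnan}, the polar part of $\K$ is locally $\sum_jj!\,g_j\rho^{-j-1}$, with $g_j$ analytic in $(y,t)$. Put $\wt u=\sum_j(-1)^jg_j\delta^{(j)}(\rho)$. Up to the factor $2\pi i$, this is the difference between the boundary values of the polar part at $\rho-i0$ and $\rho+i0$. So it does not depend on the defining function or on the local representation. The hypersurface $\{\rho=0\}$ is transversal to all faces of $\R^a\times[0,\infty)^b$. Hence we may define
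\[
u(y)=\int_{t\geq0}\wt u(y,t)\,dt,
\]
which means $u=\wt u$ if $b=0$.

Write $t=s\vartheta$ as in Lemma \ref{lmroots}. Then $\{\rho=0\}$ is an analytic graph $s=R(y,\vartheta)$, and $R>0$ for $y\in B$. This shows that $u$ is analytic in $B$. Near $y(\theta)$, \eqref{eqpolar} gives $\wt u=\sum(-1)^jP_j\delta^{(j)}(r)$, so
\[
u=-\sum_j\p_\sigma^{j+1}\int_{\Om_y}P_j(x,t)\,dt .
\]
Each integral here is $1_B$ times an analytic function. Thus $u$ is admissible. Integrating first in $\sigma$, we find
\[
\wt\ell(\theta,k)=\iint e^{-k\varphi(x,t)}P(-k,x,t)\,dx\,dt .
\]
We claim that $\wt\ell\,\ell^\vee=(-1)^b(-2\pi)^{a-1}$. A constant multiple of $u$ then satisfies \eqref{eqkey}. If $b=0$, the claim is \eqref{eqinv}. If $b>0$, we evaluate \eqref{eqinv} at $\al=-\one$, in the spirit of Ramanujan's master theorem. To this end expand
\begin{align*}
e^{-k(\varphi(x,t)-\varphi(x,0))}&=e^{-kc(x)\cdot t}\sum_\nu E_\nu(k,x)t^\nu,\\
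e^{-k(\varphi(x,t)-\varphi(x,0))}P(-k,x,t)&=e^{-kc(x)\cdot t}\sum_\nu E'_\nu(k,x)t^\nu .
\end{align*}
Here $E_0=1$, and $E_\nu,E_\nu'$ are polynomials in $k$ of degrees at most $|\nu|/2$ and $n+|\nu|/2$. By \eqref{eqell} and \eqref{eqgen},
\begin{align}
\frac{\ell_\al(k)}{\al!}&=k^{-1}\int e^{-k\varphi(x,0)}\sum_\nu E_\nu\,\frac{(\al+\nu)!}{\al!}\,(kc(x))^{-\al-\nu-\one}\,dx,\label{eqi1}\\
\al!\,T_\al(-k,x)&=\sum_\nu E'_\nu\,\frac{\al!}{(\al-\nu)!}\,(-kc(x))^{\al-\nu}.\label{eqi2}
\end{align}
The quotients of factorials are polynomials in $\al$. So are the derivatives of $(c(x)/c(0))^{\pm\al}$ at $x=0$. When we insert \eqref{eqi1} and \eqref{eqi2} in \eqref{eqinv}, the factors $(-kc(0))^{\mp\al}$ cancel. Each power of $k$ receives only finitely many terms, so its coefficient is a polynomial in $\al$. The identity holds on $\N^b$, and therefore it holds at $\al=-\one$.

At $\al=-\one$, only the term $\nu=0$ survives in \eqref{eqi1}, and it gives $\ell(\theta,k)$. The right side of \eqref{eqi2} becomes
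\[
(-1)^b\sum_\nu E'_\nu\,\nu!\,(kc(x))^{-\nu-\one}=(-1)^b\int e^{-k(\varphi(x,t)-\varphi(x,0))}P(-k,x,t)\,dt .
\]
This proves the claim.
\end{proof}

Theorem \ref{T1} is now a consequence of the following statement, in which $D$ no longer appears.

\begin{theorem}\label{T2}
Let $B\subseteq\R^a$, $a\geq2$, be a bounded convex domain whose boundary is analytic and positively curved. Then no admissible distribution satisfies \eqref{eqkey}.
\end{theorem}

\subsection{Radon transforms and the case of even dimension}\label{sseven}

Suppose that $u$ satisfies \eqref{eqkey}. We may assume $0\in B$. Write $S=S^{a-1}$, and let $\om(\theta)=h(\theta)+h(-\theta)$ be the width of $B$.

Let $V(\theta,s)$ and $U(\theta,s)$ be the Radon transforms of $1_B$ and $u$, that is, their direct images under $y\mapsto s=\theta\cdot y$. Both are invariant under $(\theta,s)\mapsto(-\theta,-s)$. The analytic wave front sets of $1_B$ and $u$ lie in the conormal bundle of $\p B$. So $V$ and $U$ are analytic in $(\theta,s)$ for $-h(-\theta)<s<h(\theta)$; see \cite[\S8.5]{Ho}. For $\sigma$ near $0$, the analytic Morse lemma with parameters gives
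\begin{equation}\label{eqends}
V(\theta,h(\theta)-\sigma)=\sigma_+^\kappa\,v(\theta,\sigma),\qquad U(\theta,h(\theta)-\sigma)=\p_\sigma^J\big(\sigma_+^\kappa\,v_1(\theta,\sigma)\big).
\end{equation}
Here $v$ and $v_1$ are analytic, $v(\theta,0)>0$, and $J\in\N$.

For a positive continuous function $l$ on $S$, let $\A(l)$ be the set of families of distributions on $\{\sigma<l(\theta)\}$ of the form
\[
\p_\sigma^J\big(\sigma_+^\lambda\,g(\theta,\sigma)\big),\qquad J\in\N,\quad 2\lambda\in\N,
\]
where $g$ is analytic for $\theta\in S$ and $0\le\sigma<l(\theta)$. The \emph{symbol} of such a family is its formal Laplace transform. It is obtained from the Taylor series of $g$ by the rules $\sigma_+^\mu\mapsto\Gamma(\mu+1)k^{-\mu-1}$ and $\p_\sigma\mapsto k$. By analyticity, the symbol determines the family. We call it \emph{elliptic} if its leading term is a fixed power of $k$ times a nowhere vanishing function of $\theta$.

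\begin{lemma}\label{lmvolt}
The set $\A(l)$ is closed under convolution in $\sigma$, and symbols multiply. An element with elliptic symbol has a convolution inverse in $\A(l)$. The same holds with smooth functions $g$ in place of analytic ones.
\end{lemma}

\begin{proof}
The first assertion follows from
\[
(\sigma_+^\lambda g)*(\sigma_+^{\lambda'}g')=\sigma_+^{\lambda+\lambda'+1}\int_0^1x^\lambda(1-x)^{\lambda'}g(\sigma x)\,g'(\sigma-\sigma x)\,dx .
\]
For the second, convolve with a derivative of a power of $\sigma_+$ and divide by a function of $\theta$, so that the symbol becomes $1+O(1/k)$. The element is then $\delta-Yg$. Its inverse is the Neumann series $\sum_j(Yg)^{*j}$. If $|g|\le C$, the $j$-th term is bounded by $C^j|\sigma|^{j-1}/(j-1)!$ for $j\ge1$. This bound holds locally for complex $\theta$, and for $\sigma$ in a convex complex neighborhood of any $[0,l']$ with $l'<l(\theta)$. In the smooth case similar bounds hold for all derivatives.
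\end{proof}

The two families in \eqref{eqends} belong to $\A(\om)$, and their symbols are $\ell$ and $\wt\ell$. The symbol $\ell$ is elliptic of order $-\kappa-1$. By \eqref{eqkey}, $\wt\ell$ is elliptic of order $\kappa+1$.

\smallskip

{\bf Proof of Theorem \ref{T2} for even $a$.} Now $\kappa$ is half an odd integer. Put
\[
F(\theta,\sigma)=U(\theta,h(\theta)-\sigma),\qquad W(\theta,\sigma)=\sigma_+^\kappa\,v(\theta,-\sigma).
\]
At first $W$ is defined only for small $\sigma$. Its symbol is $-\ell^\vee$. By \eqref{eqkey} and Lemma \ref{lmvolt}, it extends to the element $-F^{-1}$ of $\A(\om)$.

\smallskip

{\bf Claim.} There is a continuous nowhere vanishing function $c(\theta)$ such that, uniformly in $\theta$,
\begin{equation}\label{eqblow}
\p_\sigma^{a+1}W(\theta,\sigma)=(c(\theta)+o(1))\,(\om(\theta)-\sigma)^{-\kappa-2}\quad\text{as }\sigma\uparrow\om(\theta).
\end{equation}

{\bf Proof of Claim.} The symbol $k^{\kappa+1}$ corresponds to $\sigma_+^{-\kappa-2}/\Gamma(-\kappa-1)$, and $\Gamma(-\kappa-1)$ is finite. So as $\sigma\downarrow0$, $F$ is asymptotic to a nonzero multiple of $\sigma^{-\kappa-2}$. Since $F(\theta,\sigma)=F(-\theta,\om-\sigma)$, it is asymptotic to a nonzero multiple of $(\om-\sigma)^{-\kappa-2}$ as $\sigma\uparrow\om$.

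Using a smooth cutoff, write $F=F_1+F_2$, where $F_1=0$ for $\sigma>3\om/4$ and $F_2=0$ for $\sigma<2\om/3$. By Lemma \ref{lmvolt}, $F_1$ has an inverse $G$ on $\{\sigma<2\om\}$. It is $\sigma_+^\kappa$ times a smooth function which is nonzero at $\sigma=0$. On $\{\sigma<\om\}$ we have $F_2*F_2=0$, and so
\[
W=-G+G*G*F_2 .
\]
As $2\kappa+1=a$, the distribution $\p_\sigma^{a+1}(G*G)$ is a nonzero multiple of $\delta$ plus $Y$ times a smooth function. The first part gives the main term in \eqref{eqblow}. The second contributes $O((\om-\sigma)^{-\kappa-1})$, and $G$ is smooth at $\sigma=\om$. \qed

\smallskip

For even $a$, the Radon inversion formula \cite{He} reads
\[
1_B(y)=c_a\int_S(\p_s^{a-1}\mathcal HV)(\theta,\theta\cdot y)\,d\theta,\qquad \mathcal HV(\theta,s)=\mathrm{p.v.}\!\int\frac{V(\theta,s')}{s-s'}\,ds',
\]
with $c_a\ne0$. Put $\epsilon=-\pi/\sin\pi\kappa$. Near $s=h(\theta)$, the Cauchy integral of $V$ and the function $\epsilon(s-h)^\kappa v(\theta,h-s)$ have the same jump across $\{s<h\}$. So their difference is holomorphic. The two boundary values of $(s-h)^\kappa$ on $\{s<h\}$ have mean zero. Arguing likewise at the other endpoint, we get
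\[
\mathcal HV(\theta,s)=\epsilon W(\theta,s-h(\theta))-\epsilon W(-\theta,-s-h(-\theta))+E(\theta,s),
\]
where $E$ is analytic for $-h(-\theta)-\om<s<h(\theta)+\om$.

Let $\wt B=2B-B$. This is the open convex set with support function $h+\om$, and its boundary is positively curved. On $\wt B$ the inversion formula becomes
\[
1_B=2c_a\epsilon\,I+\wt E,\qquad I(y)=\int_S(\p_\sigma^{a-1}W)(\theta,\theta\cdot y-h(\theta))\,d\theta,
\]
with $\wt E$ analytic on $\wt B$. On $B$ we have $I=0$, so $\wt E\equiv1$. Hence $I$ is constant on $\wt B\setminus\ol B$, and there
\begin{equation}\label{eqlap}
0=\Delta I(y)=\int_S(\p_\sigma^{a+1}W)(\theta,\theta\cdot y-h(\theta))\,d\theta .
\end{equation}
Let $y_*\in\p\wt B$ have outer normal $\theta_0$, and take $y=y_*-\varepsilon\theta_0$ with $\varepsilon\downarrow0$. For $y\notin\p B$, zero is a regular value of $\theta\mapsto\theta\cdot y-h(\theta)$. So the part of \eqref{eqlap} away from $\theta_0$ stays bounded. Near $\theta_0$, the quantity $\om(\theta)+h(\theta)-\theta\cdot y$ is comparable to $\varepsilon+|\theta-\theta_0|^2$. Since $\dim S=2\kappa$, \eqref{eqblow} shows that this part has absolute value comparable to $\varepsilon^{-2}$. This contradicts \eqref{eqlap}. \qed

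\subsection{The case of odd dimension and the end of the proof}\label{ssodd}

Now $\kappa$ is a positive integer. After replacing $u$ by $(-1)^\kappa u$, \eqref{eqkey} becomes
\begin{equation}\label{eqkeyodd}
\ell(\theta,k)\,\wt\ell(\theta,-k)=1 .
\end{equation}
Write $h_+=h(\theta)$ and $h_-=-h(-\theta)$. By \eqref{eqends}, $V=\wt V1_{[h_-,h_+]}$, and $U$ is $\wt U1_{[h_-,h_+]}$ plus distributions supported at $h_\pm$. The functions $\wt V$ and $\wt U$ are analytic near $\{h_-\le s\le h_+\}$. Define entire functions on $\C^a$ by
\[
f(\xi)=\int_Be^{\xi\cdot y}dy,\qquad g(\xi)=\langle u,e^{-\xi\cdot y}\rangle .
\]

\begin{lemma}\label{lmrefl}
The functions $\wt V$ and $\wt U$ extend analytically to $S\times\R$.
\end{lemma}

\begin{proof}
Up to terms supported at $\sigma=0$, the germs with symbols $\ell(\theta,k)$ and $\wt\ell(\theta,-k)$ are
\[
Y(\sigma)\wt V(\theta,h_+-\sigma)\qquad\text{and}\qquad-Y(\sigma)\wt U(\theta,h_++\sigma).
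\]
They are mutually inverse by \eqref{eqkeyodd}. Suppose $\wt V$ continues a distance $j\om$ to the left of $h_+$, for all $\theta$. By Lemma \ref{lmvolt}, $\wt U$ then continues a distance $j\om$ to the right of $h_+$. By the symmetry $(\theta,s)\mapsto(-\theta,-s)$, it also continues a distance $j\om$ to the left of $h_-$, that is, $(j+1)\om$ to the left of $h_+$. Replacing $k$ by $-k$ exchanges the roles of $\wt V$ and $\wt U$. Both functions continue a distance $\om$ to the left of $h_+$, so the lemma follows by induction.
\end{proof}

We next control the growth of the continuation. The tool is a quadratic equation, like the one for the multipliers in Floquet theory.

Since $\wt\ell$ is elliptic of order $\kappa+1$, the highest term of $u$ at $\p B$ is the $a$-th normal derivative of surface measure times a nowhere vanishing function. Multiplying $1_B$ or $u$ by $e^{\pm\zeta\cdot y}$ therefore multiplies the leading terms of its Radon transform at $h_\pm$ by nonzero factors. Integration by parts in $s$ gives a constant $C_0>1$ such that
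\[
|f(k\theta+\zeta)|\asymp|k|^{-\kappa-1}e^{h_+\re k},\qquad |g(k\theta+\zeta)|\asymp|k|^{\kappa+1}e^{-h_-\re k},
\]
uniformly for $\theta\in S$, $\re k\ge C_0-1$, and $\zeta\in\C^a$ with $\|\zeta\|\le1$. Increasing $C_0$, we may assume $|fg|\geq8$ at these points. There the function
\[
A=\frac f2\Big(1+\sqrt{1-\frac4{fg}}\Big)
\]
is holomorphic, $|A|\asymp|f|$, and $g(A^2-fA)+f=0$.

\begin{lemma}\label{lmlap}
For $\re k\geq C_0$, the Laplace transform $\int_{-\infty}^0e^{ks}\wt V(\theta,s)\,ds$ exists in the sense of distributions and equals
\[
\Psi(k,\theta):=A(k\theta)-\int_0^{h(\theta)}e^{ks}\wt V(\theta,s)\,ds .
\]
\end{lemma}

\begin{proof}
Fix $\theta$. We work in the convolution algebra of distributions on $\R$ whose support is bounded above. By Titchmarsh's theorem it has no zero divisors. Write $V=V_++V_-$, where $V_\pm=\pm\wt V1_{(-\infty,h_\pm)}$. Let $\check U(s)=U(\theta,-s)$, and write $\check U=U_++U_-$. Here $U_\pm$ is $\mp\wt U(\theta,-s)1_{(-\infty,-h_\pm)}$ plus the terms of $\check U$ supported at $-h_\pm$.

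Measured from the upper ends of their supports, $V_+$ and $U_+$ have symbols $\ell(\theta,k)$ and $\wt\ell(\theta,-k)$. Likewise $V_-$ and $U_-$ have symbols $\ell(-\theta,-k)$ and $\wt\ell(-\theta,k)$. By \eqref{eqkeyodd} and Lemma \ref{lmrefl}, $V_\pm*U_\pm=\delta$. Hence $\check U*V_+*V_-=V$. So $V_+$ and $V_-$ are the only solutions of
\[
\check U*(X*X-V*X)+V=0 .
\]
By the Paley--Wiener--Schwartz theorem, $A(k\theta)$ is the Laplace transform of a distribution supported in $(-\infty,h_+]$, and this distribution solves the same equation. It is not supported in $(-\infty,h_-]$, because $|A|\asymp|f|$. So it equals $V_+$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prpnentire}
For each $\theta$, the function $\wt V(\theta,\cdot)$ is entire of exponential type.
\end{proposition}

\begin{proof}
For odd $a$, the inversion formula \cite{He} says that $\int_S(\p_s^{a-1}V)(\theta,\theta\cdot y)\,d\theta$ is constant on $B$. Expanding at $y=0$ gives
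\[
\int_S\p_s^{j+a-1}V(\theta,0)\,(\theta\cdot y)^j\,d\theta=0,\qquad j\geq1 .
\]
The function $\p_s^{j+a-1}V(\cdot,0)$ has parity $(-1)^j$. So it is orthogonal to all spherical harmonics of degree at most $j$. Let $\wt V_m$ and $\Psi_m$ be the components of $\wt V$ and $\Psi$ in the space of spherical harmonics of degree $m$. By analyticity, $\wt V_m$ is a polynomial in $s\in\R$ of degree at most $m+a-1$, and it has parity $(-1)^m$. By Lemma \ref{lmlap}, $\Psi_m$ is a polynomial in $1/k$ of degree at most $m+a$, and
\begin{equation}\label{eqpar}
\Psi_m(-k,\theta)=-\Psi_m(k,-\theta).
\end{equation}

Let $\re k=C_0$. The function $\Psi(k,\cdot)$ extends holomorphically to a neighborhood of $S$ of radius $c/|k|$ in the complex sphere, with a bound independent of $k$. The Cauchy estimates give $\|\Delta_S^j\Psi\|\le C(2j)!(C|k|)^{2j}$ in $L^2(S)$. The eigenvalue of $-\Delta_S$ on $\Psi_m$ is at least $m^2$. Optimizing in $j$ and using \eqref{eqpar}, we get, with a new constant $c>0$,
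\[
\|\Psi_m(k,\cdot)\|\le Ce^{-cm/|k|}\qquad\text{for }\re k=\pm C_0 .
\]
On the strip $|\re k|\le C_0$ consider the vector valued function
\[
\Big(\tan\frac{\pi k}{4C_0}\Big)^{m+a}\exp\Big(\frac{cm}{2C_0-k}\Big)\Psi_m(k,\cdot).
\]
It is holomorphic and bounded, since the first factor cancels the pole at $0$. On the boundary lines the tangent has modulus $1$, and $|2C_0-k|\ge|k|$. By the maximum principle the norm of this function is at most $C$ on the whole strip.

As $k\to\infty$ in the strip, the modulus of the tangent tends to $1$ exponentially fast, while $\re\,(2C_0-k)^{-1}\geq C_0|2C_0-k|^{-2}$. So there are $R,c'>0$, independent of $m$, such that
\[
\|\Psi_m(k,\cdot)\|\le Ce^{-c'm/|k|^2}\qquad\text{for }|\re k|\le C_0,\ |k|\geq R .
\]
The supremum of a spherical harmonic of degree $m$ is at most $C(1+m)^a$ times its $L^2$ norm. Hence $\sum_m\Psi_m(k,\theta)$ converges locally uniformly on this set and has polynomial growth in $k$. It equals $\Psi(k,\theta)$ on $\re k=C_0$, and $-\Psi(-k,-\theta)$ on $\re k=-C_0$. By Lemma \ref{lmlap}, these two functions have polynomial growth in their half planes.

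Thus $\Psi(\cdot,\theta)$ extends holomorphically to $\{|k|>R\}$, with at most a pole at infinity. Its Laurent series can be inverted term by term. This shows that $\wt V(\theta,\cdot)$ agrees on $(-\infty,0)$, and hence on $\R$, with an entire function of exponential type.
\end{proof}

It follows that the series $\ell(\theta,k)$ converges for large $|k|$. By \eqref{eqkeyodd} so does $\wt\ell$, and so $\wt U(\theta,\cdot)$ is also entire of exponential type. Put $A_+=e^{kh_+}\ell(\theta,k)$ and $A_-=e^{kh_-}\ell(-\theta,-k)$. Repeated integration by parts now gives the exact formulas
\begin{equation}\label{eqfg}
f(k\theta)=A_++A_-,\qquad g(k\theta)=\frac1{A_+}+\frac1{A_-}\qquad\text{for large }|k|.
\end{equation}

\begin{lemma}\label{lmalg}
The boundary $\p B$ is contained in an algebraic hypersurface.
\end{lemma}

\begin{proof}
Let $\mathsf E=\sum\xi_j\p/\p\xi_j$, and consider the following meromorphic functions on $\C^a$:
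\[
G'=\frac{\mathsf E(f/g)}{f/g},\qquad G''=\frac{(\mathsf E(fg))^2}{fg(fg-4)} .
\]
By \eqref{eqfg}, $f/g=A_+A_-$ and $fg=2+X+X^{-1}$ at $k\theta$, where $X=A_-/A_+$. Hence, as $k\to\infty$ in $\C$,
\[
G'(k\theta)=(h_++h_-)k+O(1),\qquad G''(k\theta)=(k\,\p_k\log X)^2=\om^2k^2+O(k).
\]
These two functions of $k$ are meromorphic on $\C$, so they are rational.

Let $G$ be $G'$ or $G''$. For $\xi$ outside an algebraic cone we have $G(k\xi)=\sum_{j\ge j_0}G_j(\xi)k^j$ near $k=0$, where $G_j$ is rational and homogeneous of degree $j$. By Kronecker's criterion, the Hankel matrix $(G_{i+j}(\theta))_{i,j\ge0}$ has finite rank for each $\theta\in S$ outside this cone. By Baire's theorem the rank is bounded on an open subset of $S$. The minors are homogeneous rational functions of $\xi$, so all large minors vanish identically. By Kronecker's criterion over the field $\C(\xi)$, the function $G(k\xi)$ is rational in $(k,\xi)$. Its coefficients at $k=\infty$ are then rational in $\xi$.

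Thus $h(\xi)-h(-\xi)$ and $(h(\xi)+h(-\xi))^2$ are rational, and $h$ is algebraic. Since $\p B=\nabla h(S)$, the lemma follows.
\end{proof}

{\bf Proof of Theorem \ref{T2} for odd $a$.} Fix $\theta$. By Stokes' theorem, $V(\theta,s)$ is the integral of a polynomial $(a-2)$-form over the cycle $\p B\cap\{\theta\cdot y=s\}$. As $\p B$ is an analytic hypersurface, it lifts to the smooth part of the normalization of its complex Zariski closure. So by Lemma \ref{lmalg}, $V(\theta,\cdot)$ is a period of an algebraic form in a one-parameter algebraic family.

By the regularity theorem \cite{Ni,De}, such a period satisfies a linear differential equation with rational coefficients and only regular singular points, infinity included. An entire solution of such an equation has polynomial growth. Hence $\wt V(\theta,\cdot)$ is a polynomial. By Baire's theorem and analyticity in $\theta$, its degree is bounded.

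The theorem of Koldobsky, Merkurjev and Yaskin \cite{KMY} states that a $C^\infty$ convex body in odd dimension whose section functions are polynomials of bounded degree on their supports is an ellipsoid. So $\wt V$ is a constant multiple of $((h_+-s)(s-h_-))^\kappa$. Then $\ell(\theta,k)$ is a polynomial in $1/k$ with $\kappa+1\geq2$ nonzero terms. Therefore $A_+$ has a zero $k_0\neq0$.

The functions $e^{-k(h_++h_-)/2}A_\pm$ are linearly independent solutions of the Bessel type equation
\[
F''+\frac{2\kappa+2}{k}F'-\frac{\om^2}{4}F=0 .
\]
Their Wronskian does not vanish at $k_0$, so $A_-(k_0)\ne0$. The identities \eqref{eqfg} extend meromorphically to $\C^*$. They show that the entire function $g(k\theta)$ has a pole at $k_0$. This is a contradiction. \qed

\smallskip

By Proposition \ref{prpnred} and Theorem \ref{T2}, the case $d\geq2$ does not occur. Together with \S\ref{ssone} and Example \ref{e1}, this proves Theorem \ref{T1}. \qed

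\section{Proof of the corollaries}

{\bf Proof of Corollary \ref{C1}.} The domain $D$ is Stein. By a theorem of Barrett, Bedford and Dadok \cite{BBD}, a connected Stein manifold of dimension $n$ with an effective holomorphic action of $T^n$ is biholomorphic to a Reinhardt domain, equivariantly up to an automorphism of $T^n$. Let $F\colon D\to D'\subseteq\C^n$ be such a map. We check that $D'$ satisfies the hypotheses of Theorem \ref{T1}.

The action extends smoothly to $\ol D$ by Fefferman's theorem \cite{Fe1}. Each nonzero weight space of $\mathcal O(D)$ is spanned by a monomial in the components $F_j$ and in the reciprocals of those $F_j$ that have no zero in $D$. The algebra $\mathcal O(D)\cap C^\infty(\ol D)$ is dense in $\mathcal O(D)$, and it is preserved by the projections onto weight spaces. So all these monomials are smooth on $\ol D$.

The Fourier series of a function in this algebra converges in $C^\infty(\ol D)$. Holomorphic functions on the ambient manifold separate the points and tangent vectors of $\ol D$. Hence so do the monomials, and so does $F$. Thus $F$ is a diffeomorphism of $\ol D$ onto $\ol{D'}$, and $D'$ is smoothly bounded and strongly pseudoconvex. Flatness and sphericity are CR invariant, so Theorem \ref{T1} applies. \qed

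\smallskip

{\bf Proof of Corollary \ref{C2}.} The Bergman kernel of the ellipsoid is rational. Conversely, suppose $K$ is algebraic. Then $\p D$ is real algebraic and Bergman logarithmically flat; this part of \cite[\S5]{EXX1} holds in every dimension. By Theorem \ref{T1} it remains to exclude the Burns--Shnider domains. On the boundary of such a domain, set $w_2=\dots=w_{n-1}=0$ and $s=|z|^2$. Then
\[
|w_1|^2=\lambda_1^{-1}s^{-\gamma_1}\sin\Big(\pi\,\frac{\log s-y_-}{y_+-y_-}\Big).
\]
The right side is analytic on $(0,\infty)$ and has infinitely many zeros there. So it is not an algebraic function of $s$, and the boundary is not real algebraic. \qed

\end{document}
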